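\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\nKE}{\nu_{\mathrm{KE}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}

\title[K\"ahler--Einstein metrics on punctured Fano varieties]
{K\"ahler--Einstein metrics on\\ punctured Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
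We prove that every Fano manifold of dimension at least two admits a
K\"ahler--Einstein metric on the complement of any given point, and that
the smooth locus of every singular klt Fano variety admits one. No
stability is assumed. We determine the supremum of the volumes of these
metrics by a valuative formula. It equals the anticanonical volume exactly
when the variety is K-semistable. As a consequence, a normal
$\mathbb Q$-Gorenstein projective variety has a positive K\"ahler--Einstein
metric outside codimension two if and only if it is isomorphic in
codimension one to a klt Fano variety.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Calabi asked whether a compact K\"ahler manifold whose first
Chern class has a sign carries a K\"ahler--Einstein metric. The answer is
yes in the negative and zero cases \cite{Aubin,Yau}. In the positive case
there are obstructions, and existence is equivalent to K-polystability, for
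manifolds \cite{CDS,Tian} and also for singular Fano varieties
\cite{Li,LXZ}.

Sj\"ostr\"om Dyrefelt \cite{SD} recently showed that stability
obstructions to \emph{constant scalar curvature} can always be removed by a
blowup in codimension two. This is a K\"ahler counterpart of Taubes'
stabilization theorem \cite{Taubes}. Here we pose the same problem for the
Einstein equation. The K\"ahler class is now dictated by the variety, and a
blowup of a Fano manifold is usually not Fano, so the metric has to be
singular somewhere. We ask how small its singular set can be. The answer is
that one point suffices, and that the point is arbitrary.

Throughout, a \emph{Fano variety} is a normal complex projective variety
with klt singularities and ample anticanonical $\mathbb Q$-line bundle.

\begin{thm}\label{thm:A}
Let $X$ be a Fano variety of dimension $n\geq2$, and let $p\in X$ be any
point. Then $X_{\reg}\setminus\{p\}$ carries a smooth K\"ahler metric
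$\omega$ with $\Ric(\omega)=\omega$.
\end{thm}

The point $p$ may be singular, so \emph{the smooth locus of every singular
Fano variety is K\"ahler--Einstein}. The metrics are incomplete, by Myers'
theorem. They extend to positive currents in $c_1(X)$ with a logarithmic
pole at $p$, and this pole absorbs part of the volume $V:=(-K_X)^n$.

Our second result says exactly how much volume must be given up. For a
prime divisor $G$ over $X$, with log discrepancy $A(G)$, and for
$0<\nu\leq V$, put
\begin{equation}\label{eq:Snu}
 S_\nu(G):=\frac1\nu\int_0^\infty
 \bigl(\vol(-K_X-tG)-V+\nu\bigr)_+\,dt,
\end{equation}
where $x_+=\max(x,0)$. Define the \emph{K\"ahler--Einstein volume}
\[
 \nKE(X):=\sup\bigl\{\nu\in(0,V]:\ S_\nu(G)\leq A(G)
 \text{ for all }G\bigr\}.
\]
We call a Zariski open subset of $X_{\reg}$ \emph{big} if its complement in
$X$ has codimension at least two.

\begin{thm}\label{thm:B}
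Let $X$ be a Fano variety of dimension $n\geq2$, with stability threshold
$\delta(X)$.
\begin{enumerate}
\item For every $p\in X$ and every $0<\nu<\nKE(X)$ there is a K\"ahler
metric on $X_{\reg}\setminus\{p\}$ with $\Ric(\omega)=\omega$ and
$\int\omega^n=\nu$.
\item Every K\"ahler metric with $\Ric(\omega)=\omega$ on a big open subset
of $X$ satisfies $\int\omega^n\leq\nKE(X)$.
\item One has $\nKE(X)\geq\min\{1,\delta(X)\}^n\,V>0$. Moreover,
$\nKE(X)=V$ if and only if $X$ is K-semistable.
\end{enumerate}
\end{thm}

Thus, on a punctured Fano variety, instability obstructs only the volume of
a K\"ahler--Einstein metric. If many poles are allowed, they can be taken
to be ordinary ones, and we get an Einstein version of the point-blowup
problem discussed in \cite{SD}.

\begin{thm}\label{thm:C}
Let $X$ be a Fano manifold of dimension $n\geq2$ and let
$0<\nu<\nKE(X)$. For $M$ sufficiently large, let $\pi:Y\to X$ be the blowup
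of $M$ very general points, with total exceptional divisor $E$, and put
$a=((V-\nu)/M)^{1/n}$. Then $\pi^*c_1(X)-aE$ is a K\"ahler class. It
contains a positive current $\omega$ with bounded potentials, which is a
smooth K\"ahler metric off $E$ and satisfies
\[
 \Ric(\omega)=\omega-(n-1-a)[E].
\]
\end{thm}

It has long been known that a Fano manifold is K\"ahler--Einstein outside a
suitable \emph{divisor}, with a small cone angle \cite{Berman,JMR}. The
closest work to ours is Trusiani's theory of K\"ahler--Einstein metrics
with prescribed singularities \cite{Tru1,Tru2}. It gives criteria for a
given singularity type to support such a metric, and \cite{Tru1} estimates
the relevant alpha invariant for poles at finitely many points. Question~1
of \cite{Tru1} asks for a description of the singularity types that occur.
We show that types with a single pole always occur, and we find the
supremum of the masses of all types that occur. We know of no earlier
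result giving existence outside codimension two on an arbitrary Fano
manifold.

Volume quantiles were introduced into K-stability by Jin, Rubinstein and
Tian \cite{JRT}. Their invariants average the \emph{largest} vanishing
orders along $G$ and lie between the alpha and delta invariants. The
quantity \eqref{eq:Snu} averages the \emph{smallest} ones.

\subsection{Calabi's problem, birational geometry, toric varieties}
The following consequences are proved in Section~\ref{sec:app}.

\textbf{a)} Let $X$ be a compact complex manifold of dimension at least two
and $p\in X$. Then $X\setminus\{p\}$ admits a K\"ahler--Einstein metric if
and only if $X$ is K\"ahler and $c_1(X)$ is positive, zero or negative.
Calabi's question therefore has a positive answer for all three signs once
a point is deleted.

\textbf{b)} A normal projective variety with $\mathbb Q$-Cartier canonical
divisor has a big open subset with $\Ric(\omega)=\omega$ if and only if it
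is isomorphic in codimension one to a Fano variety.

\textbf{c)} For a toric Fano variety, $\nKE$ is obtained by cutting the
polytope with one hyperplane. For the blowup of $\mathbb P^2$ in a point it
is $3+2\sqrt3$, whereas $V=8$.

\subsection{Comments on the proof}
As in \cite{SD}, we use no gluing, and the task is to choose a centre for
which a delta invariant can be controlled. We impose on the
pluri-anticanonical sections vanishing conditions which use up the volume
$V-\nu$. Suppose these conditions were independent of vanishing along a
divisor $G$. They would then discard the sections vanishing most along $G$,
and the expected vanishing order would drop to $S_\nu(G)$.

The difficulty is to achieve this for all $G$ at once, with conditions
supported at one point. We use $M$ long, very general jets of arcs through
$p$. By the multiplier ideal argument of Blum and Jonsson \cite{BJ},
vanishing along any $G$ is approximated by a linear system that depends on
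a bounded number $d$ of parameters. Such a system can be in special
position with respect to at most $d$ of the jets. The remaining jets are
specialized onto a complete intersection curve, where the volume is
computed exactly. This kind of specialization is familiar from the study of
Seshadri constants and Okounkov bodies \cite{Kuchle,WN}. The metric is then
produced by the variational theory of Darvas and Zhang \cite{DZ}. The
converse inequality combines Berndtsson's convexity theorem with a mass
inequality of Darvas, Di Nezza and Lu.

\medskip
\paragraph{\textbf{Outline of the paper.}}
Section~2 collects the background on thresholds and Monge--Amp\`ere
equations. Section~3 contains the main estimate, for the blowup of very
general jets. Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved
in Section~4, and the applications in Section~5.

\section{Preliminaries}

\noindent Unless otherwise stated, $X$ is a Fano variety of dimension
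$n\geq2$, and $L:=-K_X$. We often omit pullbacks from the notation. We use
$\ddc=\frac{i}{2\pi}\partial\bar\partial$, so that Ricci forms represent
$c_1$.

\subsection{Truncated stability thresholds}
For a prime divisor $G$ over $X$, write $g_G(t):=\vol(L-tG)$ for $t\geq0$,
and $g_G(t):=V$ for $t<0$. Let $T(G):=\sup\{t:g_G(t)>0\}$. By \cite{BJ}
there is a constant $\alpha>0$, the alpha invariant, such that
\begin{equation}\label{eq:alpha}
 T(G)\leq A(G)/\alpha\qquad\text{for all }G.
\end{equation}
Set $\delta_\nu:=\inf_G A(G)/S_\nu(G)$. Then $\delta_V=\delta(X)>0$ is the
usual stability threshold, and $X$ is K-semistable if and only if
$\delta(X)\geq1$, see \cite{FO,BJ}.

\begin{lem}\label{lem:mono}
If $0<\nu'\leq\nu\leq V$, then
$\delta_{\nu'}\geq(\nu/\nu')^{1/n}\delta_\nu$. Consequently
$\delta_\nu>1$ for all $\nu<\nKE(X)$, and Theorem~\ref{thm:B}(3) holds.
\end{lem}

\begin{proof}
Let $\Delta$ be the Okounkov body of $L$ for a flag beginning with $G$, on
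a smooth model containing $G$ \cite{LM}. Then $m(t):=V-g_G(t)$ is $n!$
times the volume of $\Delta\cap\{x_1\leq t\}$. Since $L$ is semiample,
$\Delta$ meets $\{x_1=0\}$. A homothety centred at a point of this
intersection gives $m(\lambda t)\geq\lambda^nm(t)$ for $0<\lambda\leq1$.
With $\lambda^n=\nu'/\nu$ we obtain
\[
 \nu'S_{\nu'}(G)=\lambda\int_0^\infty(\nu'-m(\lambda t))_+\,dt
 \leq\lambda^{n+1}\nu S_\nu(G),
\]
that is, $S_{\nu'}(G)\leq\lambda S_\nu(G)$. This proves the inequality, and
hence that $\delta_\nu>1$ below $\nKE(X)$. Comparison with $\delta_V$ gives
the lower bound for $\nKE(X)$. Finally, if $\nKE(X)=V$, then letting
$\nu\to V$ in $S_\nu(G)\leq A(G)$ gives $\delta(X)\geq1$.
\end{proof}

\subsection{K\"ahler--Einstein currents}\label{sub:KE}
Fix a smooth positively curved metric on $L$, with curvature $\omega_0$ and
adapted measure $\mu_0$, see \cite{BBEGZ}. On a log resolution
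$\rho:Y\to X$ with exceptional divisors $E_i=\{s_i=0\}$,
\[
 \mu_0=\prod_i|s_i|^{2(A(E_i)-1)}\,dV
\]
for a smooth volume form $dV$. We identify $\omega_0$-psh functions on $X$
with $\rho^*\omega_0$-psh functions on $Y$, and write $\MA(\varphi)$ for
the non-pluripolar Monge--Amp\`ere measure \cite{BEGZ}. The
K\"ahler--Einstein equation is
\begin{equation}\label{eq:KE}
 \MA(\varphi)=e^{-\varphi}\mu_0 .
\end{equation}
No condition is placed on the singularities of $\varphi$.

Suppose that $\Ric(\omega)=\omega$ on a big open subset $U$. Then
$\varphi:=-\log(\omega^n/\mu_0)$ satisfies $\omega=\omega_0+\ddc\varphi$ on
$U$. By the Grauert--Remmert theorem it extends to an $\omega_0$-psh
function on $X$. This extension solves \eqref{eq:KE}, and its total mass is
$\int_U\omega^n$.

A \emph{subgeodesic} is a family $(\varphi_s)$, with $s$ in an interval,
such that $\varphi_{\operatorname{Re}\tau}(x)$ is $\omega_0$-psh in
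$(x,\tau)$.

\begin{thm}[{\cite{Bern}, \cite[Appendix C]{BBEGZ}}]\label{thm:convex}
The function $s\mapsto-\log\int_Xe^{-\varphi_s}\mu_0$ is convex along any
subgeodesic for which the integrals are finite.
\end{thm}

\noindent The unbounded case follows from the bounded one, applied to
$\max(\varphi_s,-C)$, by monotone convergence.

We also need the envelopes of \cite{RWN}. Let $P(\varphi,\psi)$ be the
largest $\omega_0$-psh function below $\varphi$ and $\psi$. Let
$P[\psi](\varphi)$ be the upper semicontinuous regularization of
$\lim_{C\to\infty}P(\varphi,\psi+C)$.

\begin{thm}[Darvas--Di Nezza--Lu]\label{thm:DDL}
Suppose that $\int\MA(\varphi)+\int\MA(\psi)>V$. Then
$\chi:=P[\psi](\varphi)$ is $\omega_0$-psh, and
\[
 \MA(\varphi)\bigl(\{\chi=\varphi\}\bigr)
 \geq\int\MA(\varphi)+\int\MA(\psi)-V .
\]
\end{thm}

\noindent Indeed, by \cite[Theorem 1.2 and \S5]{DDL2}, $P(\varphi,\psi)$ is
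$\omega_0$-psh and its mass is at least the right-hand side. The same bound
holds for the less singular function $\chi$, by monotonicity of mass.
Finally, $\MA(\chi)\leq\mathbf 1_{\{\chi=\varphi\}}\MA(\varphi)$ by
\cite[Theorem 3.8]{DDL1}.

\subsection{A sufficient criterion for existence}
Let $\rho:Y\to X$ be a log resolution, and let $F\geq0$ be an
$\mathbb R$-divisor supported on its simple normal crossing exceptional
divisor. Suppose that $L_Y:=\rho^*L-F$ is the pullback of an ample
$\mathbb R$-divisor under a birational morphism $Y\to Y_0$. Put
\[
 S_{L_Y}(G):=\frac1{L_Y^n}\int_0^\infty\vol(L_Y-tG)\,dt .
\]

\begin{prop}\label{prop:exist}
Suppose that for some $\kappa<1$ and all prime divisors $G$ over $X$,
\begin{equation}\label{eq:crit}
 \ord_G(F)+S_{L_Y}(G)\leq\kappa A(G).
\end{equation}
Then \eqref{eq:KE} has a solution $\varphi$ of mass $L_Y^n$ such that
$\rho^*\omega_0+\ddc\varphi-[F]$ is a positive current with bounded
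potentials. It defines a smooth K\"ahler--Einstein metric on the open set
where $Y\to X$ and $Y\to Y_0$ are both isomorphisms.
\end{prop}

\begin{proof}
This is an application of \cite{DZ}. The existence theorem there is stated
for a positive twist, which is used only to get convexity, so we indicate
the argument.

Choose a smooth semipositive form $\theta\in c_1(L_Y)$, and $\psi$ with
$\rho^*\omega_0+\ddc\psi=\theta+[F]$. By \eqref{eq:crit}, the measure
$\mu:=e^{-\psi}\mu_0$ has the form $\prod|s_i|^{2c_i}dV$ with $c_i>-1$. It
is thus tame in the sense of \cite{DZ}, and we normalize $\psi$ so that it
has mass one. Its delta invariant is
\[
 \delta_\mu=\inf_G\frac{A(G)-\ord_G(F)}{S_{L_Y}(G)}\geq\frac1\kappa>1 .
\]
On the finite energy class $\mathcal E^1(Y,\theta)$, let $\mathrm E$ be the
normalized Monge--Amp\`ere energy, and put
$\cL^\lambda(u):=-\lambda^{-1}\log\int e^{-\lambda u}d\mu$. These
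functionals are finite and $L^1$-continuous, because finite energy
potentials have zero Lelong numbers \cite{BBEGZ}. The functional $\cL^1$ is
convex along subgeodesics, by Theorem~\ref{thm:convex} applied to
$\psi+u_s$.

We claim that $\cL^1-\mathrm E$ is coercive. Suppose not. As in
\cite[\S5.1]{DZ}, join $0$ by geodesics to a sequence violating coercivity,
and pass to the limit. By convexity this gives a finite energy subgeodesic
ray with
\[
 \sup u_s=0,\qquad \mathrm E(u_s)\geq-s,\qquad \cL^1(u_s)\leq-s .
\]
By \cite[Theorem 1.5]{DZ}, $\delta_\mu$ is the supremum of those $\lambda$
for which $\cL^\lambda-\mathrm E$ has nonnegative slope along all such
rays. Fix one with $\lambda>1$. Choose $\beta\in(0,1)$ such that
$\int e^{-\beta u}d\mu$ is uniformly bounded when $\sup u=0$, and write
$1=(1-q)\lambda+q\beta$ with $0<q<1$. H\"older's inequality gives
\[
 s\leq-\cL^1(u_s)\leq-(1-q\beta)\cL^\lambda(u_s)+C .
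\]
The slope of $\cL^\lambda-\mathrm E$ is then at most
$1-(1-q\beta)^{-1}<0$, which is a contradiction.

By \cite[Proposition 5.2]{DZ}, there is $u\in\mathcal E^1(Y,\theta)$ with
$(\theta+\ddc u)^n=e^{-u}\mu$. The density lies in $L^{1+\epsilon}$, so $u$
is bounded \cite{BEGZ}. The Laplacian estimate of
\cite[Appendix B]{BBEGZ} applies on the stated open set, and the
Evans--Krylov and Schauder theories show that $u$ is smooth there. Take
$\varphi=\psi+u$.
\end{proof}

\section{Blowups of very general jets}\label{sec:jets}

\noindent We fix $0<\nu<V$ and construct $F$ with $L_Y^n=\nu$ such that the
left-hand side of \eqref{eq:crit} is at most $S_\nu(G)$, up to an
arbitrarily small multiple of $A(G)$.

\subsection{The centres}\label{sub:centres}
We treat two cases together.

\emph{Case I: one point.} Let $X_1\to X$ be the normalized blowup of the
maximal ideal of $p$, with exceptional Cartier divisor $D$. For small
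rational $b>0$, the class $L_b:=L-bD$ is ample, and $L_b^n\to V$ as
$b\to0$. Fix an irreducible component $D_0$ of $D$, and a log resolution
$\widetilde X$ of $X$ that dominates $X_1$. Choose a dense open subset
$D^\circ\subset D_0$ near which $\widetilde X\to X_1$ is an isomorphism and
$D_{\mathrm{red}}$ is smooth. For $N\geq2$, let $\cC$ be the variety of
subschemes $Nq\subset C$, where $C$ is a smooth curve germ transverse to
$D_0$ at a point $q\in D^\circ$. It is an iterated affine bundle over
$D^\circ$, and hence irreducible.

\emph{Case II: many points.} Here $X$ is smooth, and we put
$X_1=\widetilde X=X$, $D=0$, $L_b=L$, $N=1$ and $\cC=X$.

In both cases, a member of $\cC$ has ideal $\cI=(z_1,\dots,z_{n-1},z_n^N)$
in suitable local coordinates, with $D_0=\{z_n=0\}$ in Case I. Let $w$ be
the monomial valuation with weights $(1,\dots,1,1/N)$. For every integer
$l\geq0$,
\begin{equation}\label{eq:w}
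 \cI^l=\{f:w(f)\geq l\}.
\end{equation}

Fix a very ample divisor $H$ on $\widetilde X$. Let
$\Bbbk\subset\mathbb C$ be a countable algebraically closed field over
which all these data are defined. If $K\supset\Bbbk$ is a subfield of
$\mathbb C$, we call a complex point of a variety \emph{$K$-generic} if it
lies on no proper subvariety defined over $K$. Choose a $\Bbbk$-generic
point
\[
 (Z_1,\dots,Z_M)\in\cC^M .
\]
A very general point has this property. Let $w_j$ be the valuation attached
to $Z_j$. Put $Z=\bigcup Z_j$, let $Y_0:=\Bl_ZX_1$, and let $E$ be the
exceptional Cartier divisor of this blowup. Taking $b$ so small that
$L_b^n>\nu$, define $a>0$ and $F$ by
\begin{equation}\label{eq:a}
 a^nMN=L_b^n-\nu,\qquad F:=bD+aE .
\end{equation}
Since $Z$ is a local complete intersection of length $MN$, we have
$(L-F)^n=\nu$.

Let $Y\to Y_0$ be a log resolution, with $Y=Y_0$ in Case II. In Case I we
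choose it so that $Y\to X$ is an isomorphism over
$X_{\reg}\setminus\{p\}$. Put $L_Y=L-F$ on $Y$.

We say that the centre is \emph{sufficiently large} in the following sense.
In Case I, first $b$ is taken small, then $M$ large, and then $N$ large. In
Case II, $M$ is taken large. In the last of these limits $a\to0$. In Case I
we also have $aN\to\infty$, because $n\geq2$.

\subsection{Specialization to a complete intersection}

\begin{lem}\label{lem:ci}
Let $X'$ be a normal projective variety birational to $X_1$. Let $X^\circ$
be a smooth open subset common to both, which meets $D^\circ$ in Case I.
Let $P$ be a basepoint-free divisor on $X'$ whose linear system embeds
$X^\circ$. Let $m,k$ be positive integers with $k^nP^n\geq mN$, and with
$k\geq m$ in Case I.

Then there is a union $Z'$ of $m$ members of $\cC$, with distinct supports
in $X^\circ$, such that $kP-E'$ is nef on $\Bl_{Z'}X'$. Here $E'$ is the
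exceptional divisor. In particular,
\[
 h^0\bigl(X',lkP\otimes\cI_{Z'}^l\bigr)
 =\frac{k^nP^n-mN}{n!}\,l^n+O(l^{n-1}).
\]
\end{lem}

\begin{proof}
By Bertini's theorems, $n-1$ general members of $|kP|$ cut out a smooth
irreducible curve $C\subset X'_{\reg}$. In Case I, it meets
$D^\circ\cap X^\circ$ transversally in at least $k^{n-1}\geq m$ points, and
we choose $q_1,\dots,q_m$ among them. In Case II we choose any $m$ points
of $C\cap X^\circ$. Let $Z'=\sum Nq_j\subset C$.

The equations of $C$ induce sections of $kP-E'$. Their common zero set is
the strict transform of $C$, on which $kP-E'$ has degree $k^nP^n-mN\geq0$.
Hence $kP-E'$ is nef. The last formula is asymptotic Riemann--Roch.
\end{proof}

\begin{lem}\label{lem:ample}
If the centre is sufficiently large, then $L-F$ is ample on $Y_0$.
\end{lem}

\begin{proof}
Choose $q$ such that $P=qL_b$ is very ample on $X_1$, and let $k$ be the
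least integer with $k^nP^n\geq MN$. As $MN\to\infty$ we have $k\to\infty$
and $MN/(kq)^n\to L_b^n$. By \eqref{eq:a}, eventually $a<1/(kq)$. For the
subscheme $Z'$ of Lemma~\ref{lem:ci}, with $m=M$, the class $L_b-a'E'$ is
ample whenever $0<a'<1/(kq)$. For rational $a'$ this is an open condition
on $\cC^M$, defined over $\Bbbk$, so it holds for $Z$. The case of real
$a'$ follows by convexity.
\end{proof}

\subsection{Approximation by linear systems of bounded degree}
The next lemma adapts the uniform Fujita approximation of
\cite[\S5]{BJ}. Put $B:=K_{\widetilde X}+(n+1)H$.

\begin{lem}\label{lem:fujita}
For every $\epsilon>0$ there is an integer $r\geq1$, with $rL$ Cartier,
that has the following property. For every $G$ and every $0\leq t<T(G)$,
there is a nonzero subspace $U\subset H^0(\widetilde X,rL+B)$, with base
ideal $\cJ$, such that:
\begin{enumerate}
\item every $s\in H^0(X,lrL)$ with $\ord_G(s)\geq lrt$ vanishes along
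$\cJ^l$;
\item if $X'\to\widetilde X$ is a log resolution of $\cJ$, with
$\cJ\cdot\mathcal O_{X'}=\mathcal O_{X'}(-\Phi)$, then
$P:=rL+B+H-\Phi$ satisfies
\[
 r^{-n}P^n\leq g_G\bigl(t-\epsilon A(G)\bigr)+\epsilon .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The sections in (1) form a nonzero graded linear series on $\widetilde X$.
Let $\cJ$ be its asymptotic multiplier ideal \cite[Chapter 11]{Laz}.
Subadditivity gives (1). By Nadel vanishing and Castelnuovo--Mumford
regularity, $\mathcal O(rL+B)\otimes\cJ$ is globally generated, and we let
$U$ be its space of sections.

Since $X$ is klt, there is a constant $C_0$ such that
$A_{\widetilde X}(G)\leq C_0A(G)$ for all $G$. The definition of the
multiplier ideal then gives $\ord_G(\cJ)\geq rt-C_0A(G)$.

As $L$ is big on $\widetilde X$, we may fix $c>0$ such that $cL$ is Cartier
and $cL-B-H$ has a nonzero section. Multiplying by powers of this section
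embeds $H^0(X',lP)$ into the space of sections of $l(r+c)L$ that vanish to
order at least $l(rt-C_0A(G))$ along $G$. Since $P$ is nef,
\[
 P^n\leq(r+c)^n\,g_G\Bigl(\frac{rt-C_0A(G)}{r+c}\Bigr).
\]
By \eqref{eq:alpha}, the argument of $g_G$ is at least
$t-(c/\alpha+C_0)A(G)/r$. The function $g_G$ is nonincreasing and bounded
by $V$, so (2) holds for $r$ large, independently of $G$ and $t$.
\end{proof}

\subsection{The uniform volume estimate}
For $t\geq0$, let
\[
 h_G(t):=\vol\bigl(L_Y-(t-\ord_GF)_+\,G\bigr).
\]
This is the volume of the graded series of sections $s\in H^0(X,mL)$ with
$\operatorname{div}(s)\geq mF$ on $Y$ and $\ord_G(s)\geq mt$. It vanishes
for $t>T(G)$. When $L_Y$ is nef,
\begin{equation}\label{eq:inth}
 \int_0^\infty h_G(t)\,dt=\nu\bigl(\ord_G(F)+S_{L_Y}(G)\bigr).
\end{equation}

\begin{prop}\label{prop:key}
Let $0<\epsilon<V-\nu$. If the centre is sufficiently large, then for every
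prime divisor $G$ over $X$ and every $0\leq t<T(G)$,
\[
 h_G(t)\leq\bigl(g_G(t-\epsilon A(G))-V+\nu\bigr)_++3\epsilon .
\]
\end{prop}

\begin{proof}
Take $r$ from Lemma~\ref{lem:fujita}, and put
\[
 d:=h^0(\widetilde X,rL+B)^2,\qquad f_0:=(rL+B)\cdot H^{n-1}.
\]
These numbers do not depend on the centre. Given $G$ and $t$, let $U$ and
$\cJ$ be as in that lemma.

\emph{Step 1: all but $d$ of the jets are generic for $U$.}
The subspace $U$ is a point of a Grassmannian of dimension at most $d$. It
is therefore defined over an algebraically closed field $K\subset\mathbb C$
of transcendence degree at most $d$ over $\Bbbk$.

Let $e=\dim\cC$. The field $K(Z_1,\dots,Z_M)$ has transcendence degree at
least $Me-d$ over $K$. Adjoining the $Z_j$ one at a time raises the
transcendence degree by at most $e$ at each step. Hence it rises by exactly
$e$ for all $j$ in a set $\Lambda$ of cardinality $m\geq M-d$. The point
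$(Z_j)_{j\in\Lambda}$ of $\cC^m$ is then $K$-generic. Write
$Z_\Lambda=\bigcup_{j\in\Lambda}Z_j$.

Choose the resolution $X'$ of $\cJ$ over $K$. Let $X^\circ$ be an open
subset defined over $K$, common to $X'$, $\widetilde X$ and $X_1$, with the
following property. In Case II, $\Phi$ vanishes on $X^\circ$. In Case I,
$X^\circ$ meets $D^\circ$ and $\Phi|_{X^\circ}=fD_0$ for some $f\geq0$.
Here $f\leq f_0$, since $fD_0$ is contained in a member of $|rL+B|$. By
genericity, $Z_\Lambda$ is supported in $X^\circ$.

The divisor $P$ is the sum of the basepoint-free divisor $rL+B-\Phi$ and
the pullback of $H$. It is therefore basepoint-free and embeds $X^\circ$.

\emph{Step 2: passing to sections of $P$.}
Put $\gamma:=ar-f_0/N$ in Case I and $\gamma:=ar$ in Case II. In both cases
$\gamma/(ar)\to1$ as the centre grows, and we may assume $\gamma>0$. Fix a
nonzero section $\sigma$ of the very ample divisor $B+H$.

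Let $s\in H^0(X,lrL)$ satisfy $\operatorname{div}(s)\geq lrF$ and
$\ord_G(s)\geq lrt$. The first condition gives $w_j(s)\geq lar$ for all
$j$. By the second condition and Lemma~\ref{lem:fujita}(1), we may divide
$s\sigma^l$ by the equation of $l\Phi$. The result is a section
$s'\in H^0(X',lP)$, and the linear map $s\mapsto s'$ is injective. Since
$w_j(D_0)=1/N$ in Case I, we have in both cases
\[
 w_j(s')\geq l\gamma\qquad\text{for }j\in\Lambda .
\]

Let $k$ be the least integer such that
\begin{equation}\label{eq:k}
 k\geq1/\gamma\qquad\text{and}\qquad k^nP^n\geq mN .
\end{equation}
Then $k\geq1/(ar)$, so $k\to\infty$ uniformly in $G$ and $t$. In particular
we may assume that $k\geq M$ in Case I. If $l=kl'$, then \eqref{eq:w} shows
that
\[
 s'\in H^0\bigl(X',l'kP\otimes\cI_{Z_\Lambda}^{l'}\bigr).
\]

\emph{Step 3: specialization.}
Consider the open subset of $\cC^m$ where the supports are distinct and lie
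in $X^\circ$. Over it, the spaces
$H^0(X',l'kP\otimes\cI_{Z'}^{l'})$ are the kernels of a morphism of vector
bundles defined over $K$. Their dimension is therefore smallest at the
$K$-generic point $Z_\Lambda$. We compare with the subscheme given by
Lemma~\ref{lem:ci} and let $l'\to\infty$. This yields
\begin{equation}\label{eq:upper}
 r^nh_G(t)\leq P^n-\frac{mN}{k^n}.
\end{equation}
Since $k-1$ violates one of the conditions \eqref{eq:k},
\[
 \frac{mN}{k^n}\geq\Bigl(1-\frac1k\Bigr)^n\min\{mN\gamma^n,\,P^n\}.
\]
By \eqref{eq:a}, for a sufficiently large centre,
\[
 \frac{mN\gamma^n}{r^n}\geq\Bigl(1-\frac dM\Bigr)
 \Bigl(\frac\gamma{ar}\Bigr)^n(L_b^n-\nu)\geq V-\nu-\epsilon .
\]
We may also assume that $(1-(1-1/k)^n)V\leq\epsilon$. None of these
requirements depends on $G$ or $t$. Now \eqref{eq:upper} gives
\[
 h_G(t)\leq\bigl(r^{-n}P^n-V+\nu+\epsilon\bigr)_++\epsilon,
\]
and Lemma~\ref{lem:fujita}(2) completes the proof.
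\end{proof}

\begin{cor}\label{cor:key}
Let $\eta>0$. If the centre is sufficiently large, then for every $G$,
\[
 \ord_G(F)+S_{L_Y}(G)\leq S_\nu(G)+\eta A(G).
\]
\end{cor}

\begin{proof}
Integrate Proposition~\ref{prop:key} over $[0,T(G)]$. By
Lemma~\ref{lem:ample}, \eqref{eq:inth} and \eqref{eq:alpha},
\[
 \nu\bigl(\ord_G(F)+S_{L_Y}(G)\bigr)
 \leq\nu S_\nu(G)+\nu\epsilon A(G)+3\epsilon A(G)/\alpha .
\]
It remains to take $\epsilon$ small.
\end{proof}

\section{Existence of K\"ahler--Einstein metrics and the sharp volume bound}

\subsection{Proof of existence}

\begin{proof}[Proof of Theorems \ref{thm:A}, \ref{thm:B}(1) and \ref{thm:C}]
Let $0<\nu<\nKE(X)$. By Lemma~\ref{lem:mono}, such $\nu$ exist and satisfy
$\delta_\nu>1$. Choose $\eta>0$ with $\kappa:=\delta_\nu^{-1}+\eta<1$, and
take a sufficiently large centre. By Lemma~\ref{lem:ample} and
Corollary~\ref{cor:key}, the hypotheses of Proposition~\ref{prop:exist}
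hold, with $L_Y^n=\nu$.

In Case I, both $Y\to X$ and $Y\to Y_0$ are isomorphisms over
$X_{\reg}\setminus\{p\}$. We obtain a smooth K\"ahler--Einstein metric
there, of volume $\nu$. This proves Theorems~\ref{thm:A} and
\ref{thm:B}(1).

In Case II, $Y$ is the blowup of $M$ very general points, and
$L_Y=\pi^*L-aE$ is ample. The current
$\omega=\pi^*\omega_0+\ddc\varphi-a[E]$ has bounded potentials. Its
Monge--Amp\`ere measure is $e^{-u}|s_E|^{2(n-1-a)}dV$, with $u$ as in the
proof of Proposition~\ref{prop:exist}. Taking the Ricci curvature gives the
equation in Theorem~\ref{thm:C}.
\end{proof}

\subsection{The upper bound}
By Subsection~\ref{sub:KE}, Theorem~\ref{thm:B}(2) is a special case of the
following statement, which allows arbitrary singularities.

\begin{thm}\label{thm:upper}
If $\varphi$ is an $\omega_0$-psh solution of \eqref{eq:KE} with total mass
$\nu$, then $S_\nu(G)\leq A(G)$ for all $G$. In particular
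$\nu\leq\nKE(X)$.
\end{thm}

\begin{proof}
We work on a log resolution containing $G$. Let
$t^*:=\sup\{t:g_G(t)>V-\nu\}$, and choose $0=t_0<t_1<\dots<t_k<t^*$.

For $i\geq1$, add $t_i\log|s_G|^2$ to a potential with minimal
singularities in the big class $L-t_iG$. This gives an $\omega_0$-psh
function $\psi_i$ with mass $g_G(t_i)$ and with Lelong number at least
$t_i$ along $G$. Put $\varphi_i:=P[\psi_i](\varphi)\leq\varphi$, and
$\varphi_0:=\varphi$. By Theorem~\ref{thm:DDL},
\begin{equation}\label{eq:contact}
 \MA(\varphi)\bigl(\{\varphi_i=\varphi\}\bigr)\geq g_G(t_i)-V+\nu .
\end{equation}
The functions $P(\varphi,\psi_i+C)$ are uniformly bounded above and have
Lelong number at least $t_i$ along $G$. So the same holds for $\varphi_i$.

Consider the subgeodesic
\[
 u_s:=\max_{0\leq i\leq k}(\varphi_i+st_i),\qquad s\in\mathbb R .
\]
It satisfies $u_s\geq u_0=\varphi$. By Theorem~\ref{thm:convex}, the
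function $\ell(s):=-\log\int e^{-u_s}\mu_0$ is convex. We compare its
slopes at $0$ and at infinity.

Let $\tau(x):=\max\{t_i:\varphi_i(x)=\varphi(x)\}$. For $s\geq0$ we have
$u_s\geq\varphi+s\tau$. Hence \eqref{eq:KE} gives
$\ell(s)\geq-\log\int e^{-s\tau}\MA(\varphi)$, with equality at $s=0$.
Together with \eqref{eq:contact}, this shows that
\[
 \ell'(0^+)\geq\frac1\nu\int\tau\,\MA(\varphi)
 \geq\frac1\nu\sum_{i=1}^k(t_i-t_{i-1})\bigl(g_G(t_i)-V+\nu\bigr).
\]

Next take a small polydisc at a general point of $G$, in which $G=\{z=0\}$.
There $\varphi_i\leq t_i\log|z|^2+C$, and $\mu_0$ is comparable to
$|z|^{2(A(G)-1)}dV$. On the set $\{|z|^2<e^{-s}\}$ we therefore have
$u_s\leq C$, and for large $s$ this set has measure comparable to
$e^{-sA(G)}$. It follows that $\ell(s)\leq A(G)s+C'$, and convexity gives
$\ell'(0^+)\leq A(G)$.

As the partition is refined and $t_k\to t^*$, our lower bound for
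$\ell'(0^+)$ tends to $S_\nu(G)$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Calabi's problem on punctured manifolds}

\begin{cor}
Let $X$ be a compact complex manifold of dimension $n\geq2$, and let
$p\in X$. Then $X\setminus\{p\}$ admits a K\"ahler--Einstein metric if and
only if $X$ is K\"ahler and $c_1(X)$ is positive, zero or negative.
\end{cor}

\begin{proof}
Sufficiency follows from \cite{Aubin,Yau} and Theorem~\ref{thm:A}.

For the converse we use Miyaoka's extension argument \cite{Miy}. Suppose
that $\Ric(\omega)=\lambda\omega$ on $X\setminus\{p\}$. As $n\geq2$, the
form $\omega$ extends to a closed positive current, with a psh potential
$u$ on a ball around $p$. The convolutions of $u$ are strictly psh, and
they converge smoothly to $u$ on annuli. Gluing one of them to $u$ with a
cutoff function gives a K\"ahler form $\omega'$ on $X$ that is cohomologous
to $\omega$ on $X\setminus\{p\}$. The restriction map
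$H^2(X,\mathbb R)\to H^2(X\setminus\{p\},\mathbb R)$ is injective, so
$c_1(X)=\lambda[\omega']$.
\end{proof}

\subsection{A metric characterization of Fano varieties in codimension one}

\begin{thm}
Let $X$ be a normal projective variety of dimension $n\geq2$ such that
$K_X$ is $\mathbb Q$-Cartier. The following are equivalent.
\begin{enumerate}
\item Some big open subset of $X$ carries a K\"ahler metric with
$\Ric(\omega)=\omega$.
\item $X$ is isomorphic in codimension one to a Fano variety.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem~\ref{thm:A} shows that (2) implies (1). Assume (1), and let $U$ be
the open subset. As in Subsection~\ref{sub:KE}, $\omega$ extends to the
curvature current of a psh metric $\phi$ on $-K_X$, whose adapted measure
$e^{-\phi}$ equals $\omega^n$ on $U$. On a resolution, this current has
non-pluripolar mass $\int_U\omega^n$, which is therefore finite. It is also
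positive, so $-K_X$ is big \cite{BEGZ}.

Since $e^{-\phi}$ is integrable, $X$ is klt. By openness, in the form
\cite[Theorem B.5]{BBJ}, there is $\epsilon>0$ such that $A(G)$ is at least
$1+\epsilon$ times the Lelong number of $\phi$ along $G$, for every $G$.
This Lelong number is at least the asymptotic vanishing order of $-K_X$
along $G$ \cite{Bou}. Hence the asymptotic log canonical threshold of
$-K_X$ exceeds one, and there is an effective
$\Gamma\sim_{\mathbb Q}-K_X$ with $(X,\Gamma)$ klt, see \cite{JM}.

Write $-K_X$ as the sum of an ample and an effective $\mathbb Q$-divisor,
and perturb $\Gamma$ by the latter. This shows that $X$ is of Fano type;
compare \cite{Xu}. By \cite{BCHM}, the anticanonical model
$X\dashrightarrow X'$ exists and is a birational contraction onto a Fano
variety.

It remains to see that no divisor is contracted. On a common resolution $W$
we have $-K_X=-K_{X'}+R$, where $R\geq0$ is exceptional over $X'$. The
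curvature current of $\phi$ is then $\Theta+[R]$, where $\Theta$ is a
positive current in the class pulled back from $-K_{X'}$ \cite{Bou}.
Suppose that a prime divisor of $X$ is contracted. A general point $x$ of
it lies in $U$, and also on a curve $C\subset W$ contracted over $X'$. Near
$x$ the current $\Theta$ is the K\"ahler form $\omega$. Its restriction to
$C$ is thus well defined and has positive degree. This contradicts
$K_{X'}\cdot C=0$.
\end{proof}

\subsection{Example: toric Fano varieties}
Let $X$ be a toric Fano variety, with anticanonical polytope
$\Pi\subset\mathbb R^n$. The origin is an interior point of $\Pi$, and
$V=n!\,|\Pi|$.

\begin{prop}
There is $\xi\in\mathbb R^n$ such that
$Q:=\Pi\cap\{\langle x,\xi\rangle\leq1\}$ has barycentre $0$. For any such
$\xi$, one has $\nKE(X)=n!\,|Q|$.
\end{prop}

\begin{proof}
The function $\xi\mapsto\int_\Pi(1-\langle x,\xi\rangle)_+\,dx$ is convex
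and proper, with gradient $-\int_Qx\,dx$. A minimum point provides $\xi$.

By Berman and Berndtsson \cite{BB}, the equation $\det D^2\phi=e^{-\phi}$
has a smooth convex solution on $\mathbb R^n$ whose gradient image is the
interior of $Q$. Since $Q\subset\Pi$, it defines a solution of
\eqref{eq:KE} with mass $n!\,|Q|$. Theorem~\ref{thm:upper} gives
$\nKE(X)\geq n!\,|Q|$.

For the reverse inequality, let $n!\,|Q|<\nu\leq V$. Let $G$ be the toric
divisor over $X$ given by a primitive lattice vector $\zeta$. By
\cite[\S7]{BJ}, $S_\nu(G)-A(G)$ is the mean of $\langle x,\zeta\rangle$
over its sublevel set in $\Pi$ of volume $\nu/n!$. With $\xi$ in place of
$\zeta$ this mean is positive, since the sublevel set consists of $Q$ and a
region where $\langle x,\xi\rangle>1$. The mean remains positive for nearby
rational directions. Hence $\delta_\nu<1$.
\end{proof}

For the blowup $\mathbb F_1$ of $\mathbb P^2$ in a point, put
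$t=x_1+x_2+1$. The polytope is $\{x_1,x_2\geq-1,\ 0\leq t\leq2\}$, and its
normalized area has density $2(1+t)\,dt$. The part $\{t\leq t_0\}$ has
barycentre $0$ when $\int_0^{t_0}(t-1)(1+t)\,dt=0$, that is, when
$t_0=\sqrt3$. Therefore
\[
 \nKE(\mathbb F_1)=3+2\sqrt3 .
\]
So for every point $p$, the surface $\mathbb F_1\setminus\{p\}$ carries
K\"ahler--Einstein metrics of every volume below $3+2\sqrt3$, and none of
larger volume. The same calculation gives $\nKE=9/2$ for the quadric cone
$\mathbb P(1,1,2)$. Its smooth locus, the total space of
$\mathcal O_{\mathbb P^1}(2)$, therefore has K\"ahler--Einstein metrics of
every volume below $9/2$.

\medskip
\noindent We have not determined the asymptotics of our metrics near the
pole, beyond those of their potentials and volume forms. It also remains
open whether the value $\nKE(X)$ can be attained by a metric with a single
pole when $X$ is K-unstable.

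\begin{thebibliography}{99}\small

\bibitem{Aubin} T.~Aubin, \emph{\'Equations du type Monge--Amp\`ere sur les
vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978).

\bibitem{Berman} R.~Berman, \emph{A thermodynamical formalism for
Monge--Amp\`ere equations, Moser--Trudinger inequalities and
K\"ahler--Einstein metrics}, Adv. Math. 248 (2013).

\bibitem{BB} R.~Berman, B.~Berndtsson, \emph{Real Monge--Amp\`ere equations
and K\"ahler--Ricci solitons on toric log Fano varieties}, Ann. Fac. Sci.
Toulouse Math. 22 (2013).

\bibitem{BBEGZ} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj,
A.~Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow
on log Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem{BBJ} R.~Berman, S.~Boucksom, M.~Jonsson, \emph{A variational
approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. 34
(2021).

\bibitem{Bern} B.~Berndtsson, \emph{A Brunn--Minkowski type inequality for
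Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent.
Math. 200 (2015).

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. 23 (2010).

\bibitem{BJ} H.~Blum, M.~Jonsson, \emph{Thresholds, valuations, and
K-stability}, Adv. Math. 365 (2020).

\bibitem{Bou} S.~Boucksom, \emph{Divisorial Zariski decompositions on
compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004).

\bibitem{BEGZ} S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi,
\emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205
(2010).

\bibitem{CDS} X.~Chen, S.~Donaldson, S.~Sun, \emph{K\"ahler--Einstein
metrics on Fano manifolds, I--III}, J. Amer. Math. Soc. 28 (2015).

\bibitem{DDL1} T.~Darvas, E.~Di Nezza, C.~H.~Lu, \emph{Monotonicity of
nonpluripolar products and complex Monge--Amp\`ere equations with
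prescribed singularity}, Anal. PDE 11 (2018).

\bibitem{DDL2} T.~Darvas, E.~Di Nezza, C.~H.~Lu, \emph{The metric geometry
of singularity types}, J. Reine Angew. Math. 771 (2021).

\bibitem{DZ} T.~Darvas, K.~Zhang, \emph{Twisted K\"ahler--Einstein metrics
in big classes}, Comm. Pure Appl. Math. 77 (2024); arXiv:2208.08324.

\bibitem{FO} K.~Fujita, Y.~Odaka, \emph{On the K-stability of Fano
varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).

\bibitem{JMR} T.~Jeffres, R.~Mazzeo, Y.~Rubinstein,
\emph{K\"ahler--Einstein metrics with edge singularities}, Ann. of Math.
183 (2016).

\bibitem{JRT} C.~Jin, Y.~Rubinstein, G.~Tian, \emph{Asymptotics of discrete
Okounkov bodies and thresholds}, arXiv:2410.20694.

\bibitem{JM} M.~Jonsson, M.~Musta\c t\u a, \emph{Valuations and asymptotic
invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).

\bibitem{Kuchle} O.~K\"uchle, \emph{Multiple point Seshadri constants and
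the dimension of adjoint linear series}, Ann. Inst. Fourier 46 (1996).

\bibitem{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II},
Springer, 2004.

\bibitem{LM} R.~Lazarsfeld, M.~Musta\c t\u a, \emph{Convex bodies
associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{Li} C.~Li, \emph{$G$-uniform stability and K\"ahler--Einstein
metrics on Fano varieties}, Invent. Math. 227 (2022).

\bibitem{LXZ} Y.~Liu, C.~Xu, Z.~Zhuang, \emph{Finite generation for
valuations computing stability thresholds and applications to
K-stability}, Ann. of Math. 196 (2022).

\bibitem{Miy} Y.~Miyaoka, \emph{Extension theorems for K\"ahler metrics},
Proc. Japan Acad. 50 (1974).

\bibitem{RWN} J.~Ross, D.~Witt Nystr\"om, \emph{Analytic test
configurations and geodesic rays}, J. Symplectic Geom. 12 (2014).

\bibitem{SD} Z.~Sj\"ostr\"om Dyrefelt, \emph{CscK metrics on birational
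models of projective varieties}, arXiv:2608.03572.

\bibitem{Taubes} C.~Taubes, \emph{The existence of anti-self-dual conformal
structures}, J. Differential Geom. 36 (1992).

\bibitem{Tian} G.~Tian, \emph{K-stability and K\"ahler--Einstein metrics},
Comm. Pure Appl. Math. 68 (2015).

\bibitem{Tru1} A.~Trusiani, \emph{K\"ahler--Einstein metrics with
prescribed singularities on Fano manifolds}, J. Reine Angew. Math. 793
(2022); arXiv:2006.09130.

\bibitem{Tru2} A.~Trusiani, \emph{A relative Yau--Tian--Donaldson
conjecture and stability thresholds}, Adv. Math. 441 (2024).

\bibitem{WN} D.~Witt Nystr\"om, \emph{Okounkov bodies and the K\"ahler
geometry of projective manifolds}, arXiv:1510.00510.

\bibitem{Xu} C.~Xu, \emph{K-stability for varieties with a big
anticanonical class}, \'Epijournal G\'eom. Alg\'ebrique (2023).

\bibitem{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler
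manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl.
Math. 31 (1978).

\end{thebibliography}

\end{document}
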